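\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}
\title{UNDECIDABILITY OF RATIONAL POINTS ON GEOMETRICALLY RATIONAL VARIETIES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\val}{\operatorname{val}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}
\begin{abstract}
We show that no algorithm decides whether a smooth projective geometrically rational variety has a rational point over $\bC((x,y))$, over $\bC((t))(x)$, or over $\bQ_p(x)$.
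Over the first two fields and their finite extensions, the problem remains undecidable for varieties that have points everywhere locally.
\end{abstract}
\maketitle

\section{Introduction}

A variety is geometrically rational if it becomes birational to a projective space over an algebraic closure of the ground field.
Such varieties are rationally connected, and one expects their rational points to obey simple rules.
Over the function field of a complex curve, every smooth projective rationally connected variety has a rational point \cite{GHS}.
Over a number field, Colliot-Th\'el\`ene conjectures that the Brauer--Manin obstruction is the only one, and this would give an algorithm for the existence of a point, see \cite[Remark 5.3]{Poonen}.

The next fields to consider are $\bC((t))(x)$, $\bC((x,y))$ and $\bQ_p(x)$.
Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS} introduced reciprocity obstructions over such fields and showed that torsors under tori can violate the local-global principle.
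Over the first two fields, obstructions that account for all failures have since been found for torsors under tori \cite{Izq} and for large classes of homogeneous spaces \cite{ILA}.
Finding a corresponding theory for rationally connected varieties is an open problem, see \cite[\S 4, especially \S 4.7]{Wit}.
We show that no such theory can be both complete and effective, even for geometrically rational varieties (Theorems \ref{thm:main} and \ref{thm:padic}).

Throughout, $k$ is an algebraically closed field of characteristic $0$.
By a \emph{two-dimensional field} we mean either the function field of a curve over $k((t))$, or the fraction field of a two-dimensional excellent Henselian local domain with residue field $k$.
A variety over such a field $F$ is \emph{everywhere locally soluble} if it has a point over the completion of $F$ at every discrete valuation.

\begin{Thm}\label{thm:main}
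Let $F$ be a two-dimensional field.
There are algebraically independent elements $t,u\in F$ and an integer $d$ with the following property.
No algorithm decides whether a given smooth projective geometrically rational variety of dimension $d$ over $\bQ(t,u)$ has an $F$-point, even if the variety is known to be everywhere locally soluble over $F$.
\end{Thm}

For the two basic fields, the varieties are conic bundles of a classical shape.

\begin{Cor}\label{cor:conic}
Let $F$ be $k((t))(x)$ or $k((x,t))$.
There is an integer $N$ such that no algorithm decides, given $h\in\bQ(t,x)[v_1,\ldots,v_N]$, whether the equation
\[
w_0^2-xw_1^2=h(v_1,\ldots,v_N)
\]
has a solution in $F$.
\end{Cor}

The next corollary applies to any obstruction to the local-global principle whose presence can be verified by a finite computation.

\begin{Cor}\label{cor:obstruction}
Let $F,t,u$ be as in Theorem \ref{thm:main}.
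Let $\mathcal S$ be a recursively enumerable set of varieties over $\bQ(t,u)$, none of which has an $F$-point.
Then some everywhere locally soluble, smooth projective geometrically rational variety over $\bQ(t,u)$ has no $F$-point and is not in $\mathcal S$.
\end{Cor}

A shorter form of the argument applies to $p$-adic function fields.
Here we make no claim about local points.

\begin{Thm}\label{thm:padic}
Let $p$ be a prime number.
No algorithm decides whether a given smooth projective geometrically rational variety over $\bQ(u)$ has a $\bQ_p(u)$-point.
\end{Thm}

For \emph{arbitrary} varieties, undecidability is known over $\bQ_p(u)$ by Kim--Roush \cite{KR} and Degroote--Demeyer \cite{DD}, and over function fields over $\bC((t))$ by Demeyer \cite{Dem}.
Following Denef \cite{Den}, these proofs require some of the unknowns to lie on an elliptic curve, so the varieties they produce are not rationally connected.
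We borrow two tools from this line of work: Denef's twisted elliptic curves, and the detection of valuations by norm forms.
To our knowledge, undecidability for rationally connected varieties was not known over any of the fields above.\\

Here is the plan of the proof of Theorem \ref{thm:main}.
We let the unknowns range freely over an affine space and impose polynomial equations on them only approximately.
In Section \ref{sec:norms} we show that a single norm equation forces a list of quantities to be small at every valuation in a real interval of monomial valuations.
Conversely, the norm equation is solvable when these quantities are small in a slightly stronger sense.
An approximate point of an elliptic curve has the same reduction all along such an interval.
In Section \ref{sec:elliptic} we use this to evaluate a point of a twisted elliptic curve over $k(u)$ at $u=0$ and $u=\infty$, and two evaluations suffice to multiply integers.
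Section \ref{sec:proofs} assembles the proofs.

\section{Norms and monomial valuations}\label{sec:norms}

Fix an integer $e\geq1$ and put
\[
\Omega=k((x,y)),\qquad t=y^e,\qquad u=x/t^2.
\]
For a real number $r>-2$, let $\nu_r$ be the valuation on $\Omega$ given on $k[[x,y]]$ by
\[
\nu_r\Big(\sum c_{ij}x^iy^j\Big)=\min\{\,i(r+2)+j/e\mid c_{ij}\neq0\,\}.
\]
Thus $\nu_r(t)=1$ and $\nu_r(u)=r$, and $\nu_r(f)$ is a continuous function of $r$ for each $f\in\Omega^\times$.
If $r$ is irrational, the value group is $\frac1e\bZ\oplus\bZ r$ and the residue field is $k$.
If $r$ is rational, the residue field is $k(s)$, where $s$ is the monomial $x^iy^{-j}$ of value $0$ with $i>0$ minimal.
For $r=0$ we have $s=u$.

For $v\in\bP^n(\Omega)$, we write $v_r$ for its reduction at $\nu_r$.
We regard $v_r$ as a morphism $\bP^1_k\to\bP^n_k$, which is constant when $r$ is irrational.

\begin{Lem}\label{lem:transport}
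Let $v\in\bP^n(\Omega)$.

(1) If $v_r$ is constant for every $r\in(0,1]$, then $v_r=v_0(0)$ for these $r$.

(2) If $v_r$ is constant for every $r\in[-1,0)$, then $v_r=v_0(\infty)$ for these $r$.
\end{Lem}
\begin{proof}
Represent $v$ by a nonzero series $\sum c_{ij}x^iy^j$ with $c_{ij}\in k^{n+1}$.
Then $v_r$ is represented by the sum of the nonzero terms of least weight.
These terms lie on a compact face of the Newton polygon.
The points $v_r(0)$ and $v_r(\infty)$ are represented by the coefficients at the ends of this face with smallest and largest $i$, respectively.

The polygon has finitely many vertices.
So if $r'>r$ is close to $r$, the end with smallest $i$ is the only term of least weight for $r'$, and $v_{r'}$ is the constant $v_r(0)$.
Likewise $v_{r'}$ is the constant $v_r(\infty)$ if $r'<r$ is close to $r$.
In case (1), the function $r\mapsto v_r$ is therefore locally constant on $(0,1]$ and equals $v_0(0)$ near $0$.
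Case (2) is the same.
\end{proof}

\begin{Def}\label{def:H}
Fix a prime number $\ell$ and an integer $m\geq1$.
For a tuple $z=(z_0,\ldots,z_{m-1})$ in a ring containing $t^{\pm1}$, put
\[
Z(z)=\sum_{j=0}^{m-1}t^{j-m}z_j^m,\qquad H(z)=1+tZ(z)^\ell.
\]
\end{Def}

\begin{Lem}\label{lem:sound}
Assume that $\ell m$ is prime to $e$, and let $z\in\Omega^m$.
Then $H(z)\neq0$.
If $H(z)$ is a norm from $\Omega(u^{1/\ell})$, then $\nu_r(z_j)>0$ for all $j$ and all $r>-2$.
\end{Lem}
\begin{proof}
First let $r$ be irrational, and put $\Gamma=\frac1e\bZ\oplus\bZ r$.
Since $\ell\nmid e$, we have $1\notin\ell\Gamma+\bZ r$.
In particular $-t$ is not an $\ell$-th power, so $H(z)\neq0$.

The extension $\Omega(u^{1/\ell})/\Omega$ is totally ramified at $\nu_r$, so nonzero norms have value in $\ell\Gamma+\bZ r$.
If $\nu_r(tZ(z)^\ell)$ were negative, then $H(z)$ would have value $1+\ell\nu_r(Z(z))$, which is not in this group.
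Hence $\nu_r(Z(z))\geq-1/\ell$.
Since $m$ is prime to $e$, the nonzero terms of $Z(z)$ have distinct values modulo $m\Gamma$, so
\begin{equation}\label{eq:min}
\nu_r(Z(z))=\min_j\big(j-m+m\nu_r(z_j)\big).
\end{equation}
It follows that $m\nu_r(z_j)\geq m-j-1/\ell\geq1/2$.
By continuity, the inequality $\nu_r(z_j)\geq1/(2m)$ holds for all $r>-2$.
\end{proof}

For the converse we work over a Henselian discretely valued field $K$ of characteristic $0$.
We write $t$ for a uniformizer and $\val$ for the valuation on $\overline K$ with $\val(t)=1$.
For every real $r$, let $\gamma_r$ be the valuation on $K(u)$ with $\gamma_r(\sum c_iu^i)=\min_i(\val(c_i)+ir)$.

\begin{Def}\label{def:B}
Let $B_K$ be the ring of all $f\in K(u)$ such that $\gamma_r(f)\geq0$ for every real $r$, and $\val(\alpha)\in\bZ$ for every pole $\alpha\in\overline K^\times$ of $f$.
\end{Def}

Letting $r\to\pm\infty$, we see that each $f\in B_K$ is regular at $0$ and $\infty$, with integral values there.
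The ring $B_K$ contains $t$, $u/(u+t)$ and $1/(1+tu)$.
It also contains $f/g$ whenever $f,g\in K[u]$ have integral coefficients, $\deg f\leq\deg g$, and the constant and leading coefficients of $g$ are units.

\begin{Lem}\label{lem:zeros}
Let $z_0,\ldots,z_{m-1}\in tB_K$ and $H=H(z)$.

(1) The values $H(0)$ and $H(\infty)$ are units congruent to $1$ modulo $t$.

(2) Every pole of $H$ has order divisible by $\ell$.

(3) Every zero $\alpha\in\overline K$ of $H$ is the product of a unit and an $\ell$-th power in $K(\alpha)^\times$.
\end{Lem}
\begin{proof}
We have $H=1+tZ^\ell$ with $Z=Z(z)\in B_K$, which gives (1) and (2).
Moreover $\gamma_r(H)=0$ for all $r$.
So the numerator and the denominator of $H$, in lowest terms, have the same Newton polygon, and their roots have the same valuations.
Hence a zero $\alpha$ of $H$ has $\val(\alpha)\in\bZ$, that is, $\alpha$ is a unit times a power of $-t$.
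Finally $-t=Z(\alpha)^{-\ell}$, which gives (3).
\end{proof}

We use the following form of Faddeev's exact sequence, see \cite[\S 6.9]{GS}.
If $K$ contains the $\ell$-th roots of unity, then a class in $H^i(K(u),\bZ/\ell)$ with trivial residue at every closed point of $\bP^1_K$ comes from $H^i(K,\bZ/\ell)$.

\begin{Prop}\label{prop:norm}
Let $z_0,\ldots,z_{m-1}\in tB_K$.

(1) If the residue field of $K$ is algebraically closed of characteristic $0$, then $H(z)$ is a norm from $K(u^{1/\ell})$ to $K(u)$.

(2) Let $K=\bQ_p$, $t=p$ and $\ell=2$, and let $K(\sqrt\delta)$ be the unramified quadratic extension of $K$.
Then $H(z)$ is a reduced norm of the quaternion algebra $(\delta,u)$ over $K(u)$.
\end{Prop}
\begin{proof}
Write $H=H(z)$.
For (1), we must show that the symbol $(u,H)$ vanishes in $H^2(K(u),\bZ/\ell)$.
Its residues at $0$ and $\infty$ are powers of $H(0)$ and $H(\infty)$.
Its residue at any other point $\alpha$ is $\alpha^{\pm\operatorname{ord}_\alpha H}$.
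In a finite extension of $K$ every unit is an $\ell$-th power, so all residues vanish by Lemma \ref{lem:zeros}.
We conclude because $\Br(K)=0$.

For (2), consider $(\delta,u,H)\in H^3(K(u),\bZ/2)$.
Its residues are $(\delta,H(0))$, $(\delta,H(\infty))$, and $(\delta,\alpha)$ for the zeros $\alpha$ of odd order.
Units are norms from unramified extensions of local fields, so these vanish by Lemma \ref{lem:zeros}.
Since $H^3(K,\bZ/2)=0$, the class is zero.
By \cite[Theorem 12.2]{MS}, this means that $H$ is a reduced norm.
\end{proof}

\section{Arithmetic on an elliptic curve}\label{sec:elliptic}

Let $g(a)=a^3+a+1$, let $E$ be the elliptic curve $b^2=g(a)$ over $\bQ$, and let $P=(0,1)$.
The $j$-invariant $6912/31$ is not an integer, so $E$ has no complex multiplication.
The point $2P=(1/4,-9/8)$ is not integral, so $P$ has infinite order.
Let $E^\circ$ be the affine open subset of $E$ where $ab\neq0$, embedded as a closed curve in $\bA^3$ by $(a,b,1/ab)$.
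We have $nP\in E^\circ$ for all $n\geq2$.

For $Q=(a,b)\in E^\circ(k)$, put $\mu=au/(1+u)$.
Let $E_Q\subset\bP^2_{k(u)}$ be the cubic with affine equation
\[
g(\mu)\eta^2=g(\xi).
\]
Its fiber at $u=0$ is $E$.
We identify its fiber at $u=\infty$ with $E$ by $(\xi,\eta)\mapsto(\xi,b\eta)$.
A point $\Phi\in E_Q(k(u))$ thus has values $\Phi(0),\Phi(\infty)\in E(k)$.

\begin{Lem}[cf. \cite{Den}]\label{lem:twist}
The pairs $(\Phi(0),\Phi(\infty))$ with $\Phi\in E_Q(k(u))$ are exactly the pairs $(nP+T,\,nQ+T)$ with $n\in\bZ$ and $T\in E[2]$.
\end{Lem}
\begin{proof}
Since $a\neq0$, we have $k(u)=k(\mu)$.
So $k(u,\sqrt{g(\mu)})$ is the function field of $E_k$, with generic point $(\mu,\sqrt{g(\mu)})$.
The point $P$ lies over $u=0$, and $Q$ lies over $u=\infty$.
The map $(\xi,\eta)\mapsto(\xi,\eta\sqrt{g(\mu)})$ identifies $E_Q(k(u))$ with the set of morphisms $\psi:E_k\to E_k$ that commute with $-1$.
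Under this identification, $\Phi(0)=\psi(P)$ and $\Phi(\infty)=\psi(Q)$.
As $E$ has no complex multiplication, these morphisms are the maps $R\mapsto nR+T$ with $2T=0$.
\end{proof}

We need Matiyasevich's theorem in a normal form.

\begin{Lem}\label{lem:program}
There is a system $\Sigma$ of equations in unknowns $n_0,\ldots,n_s$ of the following shape.
For some $q<s$ and each $l>q$, it contains one equation $n_l=n_i+n_j$ or $n_l=n_in_j$ with $i,j<l$.
Besides these, it contains a single equation $n_{l^+}=n_{l^-}$.
Moreover:

(1) each of $n_1,\ldots,n_q$ is the first factor of one of the products;

(2) the set $W$ of integers $c\geq2$ such that $\Sigma$ has an integer solution with $n_0=c$ is recursively enumerable but not recursive;

(3) if $c\in W$, then $\Sigma$ has a solution with $n_0=c$ and all $n_i\geq2$.
\end{Lem}
\begin{proof}
By \cite{Mat} there is an integer polynomial $D(c,b_1,\ldots,b_{q/2})$, with $q$ even, such that the set of $c\geq2$ for which $D$ has an integer zero is not recursive.
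Write
\[
n_0\,D(n_0,\,n_1-n_2,\,\ldots,\,n_{q-1}-n_q)=D^+-D^-,
\]
where $D^+$ and $D^-$ are nonzero polynomials with nonnegative integer coefficients and no constant term.
Compute $n_1^2,\ldots,n_q^2$, $D^+$ and $D^-$ from $n_0,\ldots,n_q$ by additions and multiplications, with a new unknown for each step.
Then equate the unknowns for $D^+$ and $D^-$.
This gives (1) and (2).
Every integer is a difference of two integers that are at least $2$, and (3) follows.
\end{proof}

We translate $\Sigma$ into a list of polynomials.
For $c\geq2$, let $C_c\subset(E^\circ)^{s+1}\subset\bA^{3(s+1)}$ be the closed set of tuples $(Q_0,\ldots,Q_s)$ such that $Q_0=cP$, $Q_{l^+}=Q_{l^-}$, and $Q_l=Q_i+Q_j$ for each sum $n_l=n_i+n_j$ in $\Sigma$.
Write $Q_i=(a_i,b_i)$.
Choose defining polynomials for $C_c$ over $\bQ$ that include all the $b_i^2-g(a_i)$.
We may assume that only the two polynomials expressing $Q_0=cP$ depend on $c$.
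Put
\[
\lambda_0=\frac{t}{u+t},\qquad\lambda_\infty=\frac{t}{u^{-1}+t}.
\]

\begin{Def}\label{def:list}
Let $v=(v_1,\ldots,v_N)$ consist of the coordinates of $\bA^{3(s+1)}$, together with a pair of unknowns $(\xi,\eta)$ for each product in $\Sigma$.
Let $z_0,\ldots,z_{m-1}\in\bQ(t,u)[v]$ be the following polynomials:

(i) the chosen defining polynomials of $C_c$;

(ii) the polynomial $tv_i^e$, for each coordinate $v_i$ of $\bA^{3(s+1)}$;

(iii) for each product $n_l=n_in_j$, with its pair $(\xi,\eta)$ and with $\mu=a_ju/(1+u)$, the five polynomials
\begin{gather*}
g(\mu)\eta^2-g(\xi),\\
\lambda_0(\xi-a_i),\quad\lambda_0(\eta-b_i),\quad\lambda_\infty(\xi-a_l),\quad\lambda_\infty(b_j\eta-b_l).
\end{gather*}
We append zeros to the list so that $m$ is prime to $e$.
Fix a prime $\ell\nmid e$ and put $h_c(v)=H(z(v))$.
\end{Def}

The integers $N$ and $m$ do not depend on $c$, and $h_c$ can be computed from $c$.

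\begin{Prop}\label{prop:sound}
If $h_c(v)$ is a norm from $\Omega(u^{1/\ell})$ for some $v\in\Omega^N$, then $c\in W$.
\end{Prop}
\begin{proof}
By Lemma \ref{lem:sound}, every polynomial in the list has positive value at $v$ under every $\nu_r$ with $r\in[-1,1]$.

We first treat the points $Q_i$.
The value group of $\nu_0$ is $\frac1e\bZ$, so (ii) shows that the coordinates on $\bA^{3(s+1)}$ are integral at $\nu_0$.
By (i), they reduce to a point $(\bar Q_0,\ldots,\bar Q_s)$ of $C_c(k(u))$.
A morphism from $\bP^1$ to $E$ is constant, so each $\bar Q_i=(\bar a_i,\bar b_i)$ lies in $E^\circ(k)$.

Now let $r\in[-1,1]$, and choose $\sigma\in\Omega$ such that $(\sigma a_i,\sigma b_i,\sigma)$ is a primitive vector at $\nu_r$.
Then $\nu_r(\sigma)\geq0$, and the homogeneous equation of $E$ takes the value $\sigma^3(b_i^2-g(a_i))$ on this vector.
So $[a_i:b_i:1]_r$ lies on $E$ and is constant.
By Lemma \ref{lem:transport} it equals $\bar Q_i$.
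In particular, $a_i$ and $b_i$ are integral at $\nu_r$, with residues $\bar a_i$ and $\bar b_i$.

Next consider a product $n_l=n_in_j$, and put $\Phi=[\xi:\eta:1]$.
The element $\mu$ is integral at $\nu_r$.
Its residue is $0$ for $r>0$, is $\bar a_ju/(1+u)$ for $r=0$, and is $\bar a_j$ for $r<0$.
Homogenizing the first polynomial in (iii) as above, we find that $\Phi_0$ is a point of $E_{\bar Q_j}(k(u))$.
We also find that, for $r\neq0$, the reduction $\Phi_r$ lies on the fiber of $E_{\bar Q_j}$ at $0$ or at $\infty$.
These fibers are elliptic curves over $k$, so $\Phi_r$ is constant for $r\neq0$.
Lemma \ref{lem:transport} gives $\Phi_1=\Phi_0(0)$ and $\Phi_{-1}=\Phi_0(\infty)$.

Since $\nu_1(\lambda_0)=0$ and $\nu_{-1}(\lambda_\infty)=0$, the other four polynomials in (iii) show that $\Phi_0(0)=\bar Q_i$ and $\Phi_0(\infty)=\bar Q_l$.
By Lemma \ref{lem:twist},
\begin{equation}\label{eq:product}
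\bar Q_i=nP+T,\qquad\bar Q_l=n\bar Q_j+T
\end{equation}
for some $n\in\bZ$ and $T\in E[2]$.

Let $\Lambda=\bZ P\oplus E[2]$, and let $\pi:\Lambda\to\bZ$ be the projection.
We have $\bar Q_0=cP\in\Lambda$.
By \eqref{eq:product} and Lemma \ref{lem:program}(1), the points $\bar Q_1,\ldots,\bar Q_q$ lie in $\Lambda$.
By induction on $l$, so do all the $\bar Q_l$.
The equations of $C_c$ and the relations \eqref{eq:product} now show that the integers $\pi(\bar Q_i)$ solve $\Sigma$ with $n_0=c$.
\end{proof}

For the rest of this section, $K$ is the Henselization of $\Qb(t)$ at $t=0$.

\begin{Prop}\label{prop:complete}
If $c\in W$, then $C_c(\Qb)\neq\emptyset$, and there is $v\in K(u)^N$ such that $h_c(v)$ is a nonzero norm from $K(u^{1/\ell})$.
\end{Prop}
\begin{proof}
Take a solution of $\Sigma$ with $n_0=c$ and all $n_i\geq2$, and put $Q_i=n_iP$.
This is a point of $C_c(\Qb)$.
The polynomials (i) vanish at it, and the polynomials (ii) take values in $t\Qb$.

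For a product $n_l=n_in_j$, Lemma \ref{lem:twist} over $\Qb$ gives a point $(\xi,\eta)\in E_{Q_j}(\Qb(u))$ with values $Q_i$ at $0$ and $Q_l$ at $\infty$.
Neither value is the origin of $E$, so $\xi$ and $\eta$ are regular at $0$ and $\infty$.
The first polynomial in (iii) vanishes.
Each of $\xi-a_i$ and $\eta-b_i$ has the form $u\epsilon/(1+u)$, where $\epsilon\in\Qb(u)$ is regular at $0$ and $\infty$.
Its product with $\lambda_0$ is
\[
t\cdot\frac{u}{u+t}\cdot\frac{\epsilon}{1+u}\in tB_K.
\]
Exchanging $u$ and $u^{-1}$ gives the same conclusion for the last two polynomials.
Thus all $z_j(v)$ lie in $tB_K$, and Lemma \ref{lem:zeros}(1) and Proposition \ref{prop:norm}(1) apply.
\end{proof}

Locally, the norm equation is solvable whether or not $c\in W$.

\begin{Prop}\label{prop:local}
Let $M\supset K(u)$ be a field that is complete for a discrete valuation $\omega$.
If $\omega(t)=0$, assume that the residue field has trivial Brauer group.
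If $C_c(\Qb)\neq\emptyset$, then there is $v\in M^N$ such that $h_c(v)$ is a nonzero norm from $M[T]/(T^\ell-u)$.
\end{Prop}
\begin{proof}
The unit group of the valuation ring of $K$ is divisible, so $\omega$ vanishes on it.
In particular $\omega$ is trivial on $\Qb$, and $\omega(1+t)=0$, so $\omega(t)\geq0$.
If $\omega(t)=0$, then $\omega$ is trivial on $K$.
Every unit of $M$ with residue $1$ is an $\ell$-th power.

Suppose first that the symbol $(u,t)\in\Br(M)[\ell]$ vanishes, so that $t$ is a norm.
The polynomial $Z(z(v))$ is nonconstant, by \eqref{eq:min} and (ii).
Choose $v$ such that $tZ(z(v))^\ell$ has negative value.
Then $h_c(v)$ is $t$ times a nonzero $\ell$-th power, hence a norm.

Now suppose that $(u,t)\neq0$.
By the assumption on the residue field, $\omega(t)$ and $\omega(u)$ are not both zero.
For $f\in\{1,t,t^{-1}\}$ we have
\begin{equation}\label{eq:nocancel}
\omega(u+f)=\min(\omega(u),\omega(f)).
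\end{equation}
Indeed, otherwise $-u/f$ would be an $\ell$-th power, and $(u,t)=(-f,t)=0$.

Choose a point of $C_c(\Qb)$.
For each product $n_l=n_in_j$, the element $\mu$ is integral by \eqref{eq:nocancel}, and we put
\[
(\xi,\eta)=
\begin{cases}
(\mu,\,1)&\text{if }\omega(u)=0,\\
(a_i,\ b_i/\sqrt{g(\mu)})&\text{if }\omega(u)>0,\\
(a_l,\ b_l/\sqrt{g(\mu)})&\text{if }\omega(u)<0.
\end{cases}
\]
The square root is taken congruent to $1$ modulo $u$ in the second case, and to $b_j$ modulo $u^{-1}$ in the third.
Then $\xi$ and $\eta$ are integral, and the first polynomial in (iii) vanishes.

We claim that the other four have positive value at least $\omega(t)$.
If $\omega(u)=0$, this holds because $\omega(\lambda_0)=\omega(\lambda_\infty)=\omega(t)>0$.
If $\omega(u)>0$, then $\xi-a_i$ and $\eta-b_i$ are divisible by $u$, while
\[
\omega(\lambda_0u)=\max(\omega(t),\omega(u)),\qquad\omega(\lambda_\infty)=\omega(t)+\omega(u).
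\]
The case $\omega(u)<0$ is symmetric.

If $\omega(t)>0$, all $z_j(v)$ are therefore divisible by $t$, and $h_c(v)$ has residue $1$.
If $\omega(t)=0$, each $z_j(v)$ has the same residue as an element of $t\Qb$.
Then $h_c(v)$ has the same residue as an element of $1+t\Qb[t]$, which is a nonzero $\ell$-th power in $K$.
In both cases $h_c(v)$ is a nonzero $\ell$-th power.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

We first place a two-dimensional field between $K(u)$ and $\Omega$.

\begin{Lem}\label{lem:embed}
Let $F$ be a two-dimensional field.
For some $e\geq1$ there is an embedding $F\subset\Omega$ such that $F$ contains $t=y^e$, $u=x/t^2$, and the Henselization $K$ of $\Qb(t)$ at $t=0$.
Moreover, if $\omega$ is a discrete valuation on $F$ with $\omega(t)=0$, then its residue field has trivial Brauer group.
\end{Lem}
\begin{proof}
If $F$ is a function field over $k((t))$, put $A=k[[t]]$.
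Otherwise let $A$ be the given local domain, which we may replace by its normalization, and let $t$ be a nonzero element of its maximal ideal.
In both cases $A$ is Henselian with residue field $k$, so $K\subset F$.

By resolution of surfaces \cite{Lip}, there is a regular model of $F$, proper over $A$, whose closed fiber is a curve.
Choose a closed point of this fiber at which the reduced divisor of $t$ is regular.
Let $x,y_0\in F$ be regular parameters there, with $y_0$ an equation of that divisor.
The completed local ring is $k[[x,y_0]]$, and $t$ is $y_0^e$ times a unit.
Multiplying $y_0$ by an $e$-th root of the unit gives $y$ with $t=y^e$.

Let $\omega$ be a discrete valuation with $\omega(t)=0$.
It vanishes on the divisible group $A^\times$, so it is nonnegative on $A$.
If $A=k[[t]]$, its residue field is finite over $k((t))$.
Otherwise its center is a prime $\fp$ of height one, and its residue field is the fraction field of $A/\fp$.
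Either way the residue field is a Henselian discretely valued field with residue field $k$, so its Brauer group is trivial.
\end{proof}

Recall that a field is \emph{large} if the rational points of a smooth integral variety over it are Zariski dense as soon as there is one.
The fraction field of a Henselian local domain that is not a field is large \cite{Pop}.
This applies to $\Omega$ and to every complete discretely valued field.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $e,t,u$ as in Lemma \ref{lem:embed}, and let $h_c$ be as in Definition \ref{def:list}.
Let $\mathrm N(w)$ be the norm form of the extension of $\bQ(t,u)$ generated by $u^{1/\ell}$.
Let $U_c\subset\bA^{\ell+N}$ be the variety
\[
\mathrm N(w)=h_c(v)\neq0.
\]
Over an algebraic closure its equation becomes $w_1\cdots w_\ell=h_c(v)\neq0$.
So $U_c$ is smooth and geometrically rational, of dimension $d=N+\ell-1$.
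Let $V_c$ be a smooth projective variety over $\bQ(t,u)$ containing $U_c$ as a dense open subset.
It exists by \cite{Hir}.
It can be found from $c$ by exhaustive search, since the required properties can be checked by elimination theory.

If $c\in W$, then $U_c(F)\neq\emptyset$ by Proposition \ref{prop:complete}.
Conversely, suppose that $V_c(F)\neq\emptyset$.
Since $\Omega\supset F$ is large, we have $U_c(\Omega)\neq\emptyset$, so $c\in W$ by Proposition \ref{prop:sound}.
Thus
\begin{equation}\label{eq:equiv}
V_c(F)\neq\emptyset\iff c\in W.
\end{equation}

The set $W'$ of $c\geq2$ with $C_c(\Qb)\neq\emptyset$ is recursive, and it contains $W$ by Proposition \ref{prop:complete}.
For $c\in W'$, the variety $V_c$ is everywhere locally soluble by Proposition \ref{prop:local} and Lemma \ref{lem:embed}.
An algorithm as in the statement would therefore decide membership in $W$, contradicting Lemma \ref{lem:program}(2).
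\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conic}]
Both fields lie between $K(u)$ and $\Omega=k((x,t))$, so we may take $e=1$ and $\ell=2$.
Since $u=x/t^2$, the norms from $F(\sqrt u)$ are the values of $w_0^2-xw_1^2$.
By Propositions \ref{prop:sound} and \ref{prop:complete}, the equation with $h=h_c$ is solvable in $F$ exactly when $c\in W$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:obstruction}]
Suppose not.
By \eqref{eq:equiv}, an integer $c\geq2$ lies outside $W$ if and only if $c\notin W'$ or $V_c\in\mathcal S$.
So the complement of $W$ is recursively enumerable, and $W$ is recursive, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:padic}]
By theorems of Pheidas \cite{Phe} for $p$ odd and Videla \cite{Vid} for $p=2$, no algorithm decides whether a finite system of polynomial equations over $\bF_p[u]$ has a solution in $\bF_p(u)$.
We reduce this problem to ours.

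Let $S\subset\bF_p(u)$ be the ring of functions that are regular at $0$ and $\infty$.
Fix an irreducible quadratic polynomial $\rho\in\bF_p[u]$ and a prime $p'\neq p$, and put $\theta=1+u/\rho$.
Then $\theta(0)=\theta(\infty)=1$.
As $\theta$ has a simple pole, it is not a $p'$-th power in $\bF_p(u)$.
Given a system, divide by a power of $\rho$ so that its coefficients lie in $S$.
Homogenize it with a new unknown $v_0$, and add the equation
\[
v_0v'=(v'')^{p'}-\theta
\]
in two further unknowns.
Call the result $\Sigma'$.

A solution of $\Sigma'$ in $\bF_p(u)$ has $v_0\neq0$, so it gives a solution of the original system.
Conversely, a solution of the original system can be written with numerators in $S$ and a common denominator $v_0\in S\setminus\{0\}$.
By Hensel's lemma and the Chinese remainder theorem, $\theta$ is a $p'$-th power in $S/v_0S$.
So $\Sigma'$ then has a solution in $S$.

Let $\widetilde S\subset\bQ(u)$ be the ring of fractions $f_1/f_2$ with $f_1,f_2\in\bZ[u]$, $f_2$ monic, $p\nmid f_2(0)$ and $\deg f_1\leq\deg f_2$.
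Then $\widetilde S/p\widetilde S=S$ and $\widetilde S\subset B_{\bQ_p}$.
Let $z_0,\ldots,z_{m-1}$ consist of lifts to $\widetilde S$ of the polynomials in $\Sigma'$, together with $p$ times each unknown.
Put $h=H(z)$, formed with $t=p$ and $\ell=2$.
Choose $\delta\in\bZ$ such that $\bQ_p(\sqrt\delta)$ is the unramified quadratic extension of $\bQ_p$.
Let $U$ be the variety
\[
\Nrd(w)=h(v)\neq0,
\]
where $\Nrd$ is the reduced norm of the quaternion algebra $(\delta,u)$ over $\bQ(u)$.
Over an algebraic closure $\Nrd$ becomes the $2\times2$ determinant, so $U$ is smooth and geometrically rational.
As before, we can compute a smooth projective compactification $V$ of $U$.

If the original system is solvable, lift a solution of $\Sigma'$ from $S$ to $\widetilde S$.
All the $z_j$ then take values in $p\widetilde S$, so $U(\bQ_p(u))\neq\emptyset$ by Proposition \ref{prop:norm}(2).

Conversely, suppose that $V(\bQ_p(u))\neq\emptyset$.
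Let $M$ be the completion of $\bQ_p(u)$ at the Gauss valuation $\gamma_0$.
It is large, so $U$ has a point $(w,v)$ over $M$.
Write $\Nrd(w)=\mathrm N(w_1)-u\,\mathrm N(w_2)$, where $\mathrm N$ is the norm from the unramified extension $M(\sqrt\delta)$.
Nonzero norms from $\bF_{p^2}(u)$ to $\bF_p(u)$ have even order at $u=0$.
So the two terms cannot cancel to leading order, and $\gamma_0(\Nrd(w))$ is even.
Since $h(v)=1+pZ^2$ with $Z=Z(z(v))$, this forces $\gamma_0(Z)\geq0$.
The nonzero terms of $Z$ have distinct values modulo $m$, so $\gamma_0(z_j(v))\geq1$ for all $j$.
Hence $v$ is integral, and its reduction solves $\Sigma'$ in $\bF_p(u)$.
Thus $V$ has a $\bQ_p(u)$-point exactly when the original system is solvable.
\end{proof}

\noindent\emph{Remark}.
We do not know whether Theorem \ref{thm:main} holds over $\bC(x,y)$.
Proposition \ref{prop:sound} applies to this field, since it is a subfield of $\Omega$.
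What is missing is the converse: Proposition \ref{prop:norm} uses the Henselian property of $K$ to make the residues vanish.

\end{document}
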